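\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\hs}{h_{\mathrm{hs}}}

\title{Entropy and horseshoes for smooth group actions on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Geometric entropy, circle diffeomorphisms, horseshoes, semicontinuity}

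\begin{document}

\begin{abstract}
We study how the Ghys--Langevin--Walczak entropy of a finitely generated group acting on the circle depends on its generators. We prove that, for $C^\infty$ generators, horseshoes carry at least one half of the entropy. Consequently, at least one half of the entropy persists under $C^0$ perturbations. The constant is optimal: entropy is not lower semicontinuous, even in the $C^\infty$ topology, and it can drop by a factor arbitrarily close to two. The bound of one half fails in class $C^r$ for every finite $r$. For minimal actions no entropy is lost. The sharp bound also holds for smooth foliated circle bundles.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a finite tuple of orientation-preserving homeomorphisms of the circle $\T=\mathbb R/\mathbb Z$, and let $\Gamma$ be the group that they generate. Each element of $\Gamma$ has zero topological entropy, but together they may distinguish exponentially many points. Ghys, Langevin and Walczak \cite{GLW} measured this complexity as follows. A \emph{word} of length $n$ is a composition of $n$ letters, each of which is a member of $S$ or its inverse. A subset of $\T$ is \emph{$(n,\varepsilon)$-separated} if any two of its points are moved at least $\varepsilon$ apart by some word of length at most $n$. If $s_n(\varepsilon)$ is the largest cardinality of such a set, the \emph{entropy} of $S$ is
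\[
 h(S)=\lim_{\varepsilon\to0}\limsup_{n\to\infty}\frac1n\log s_n(\varepsilon).
\]

For a single map in low dimension, entropy is accounted for by horseshoes. This is due to Misiurewicz and Szlenk \cite{MS,Mis} for interval maps and to Katok \cite{Katok} for $C^{1+\alpha}$ surface diffeomorphisms. Since horseshoes survive perturbations, entropy is lower semicontinuous in both settings. Group actions have their own horseshoes, also known as ping-pong systems.

Throughout, an \emph{arc} is a nonempty open interval of $\T$ of length less than one.

\begin{definition}\label{def:horseshoe}
A \emph{horseshoe} with $N$ branches and length $n\geq1$ consists of an arc $J$ and words $w_1,\dots,w_N$ of length at most $n$ such that the sets $w_i(\overline J)$ are pairwise disjoint and contained in $J$. The \emph{horseshoe entropy} $\hs(S)$ is the supremum of $\frac1n\log N$ over all horseshoes, and is zero if there are none.
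\end{definition}

Whenever $S_j\to S$ uniformly, generator by generator, one has the elementary bounds
\begin{equation}\label{eq:basic}
 \hs(S)\leq h(S),\qquad \hs(S)\leq\liminf_{j\to\infty}h(S_j).
\end{equation}
Upper semicontinuity fails for a simple reason. Suppose that $f(x)=x/3$ near $0$, and let $R_\theta$ be the rotation by a small $\theta>0$. Then $f$ and $R_\theta f$ form a horseshoe on $(-\theta/4,7\theta/4)$. Hence $h(f,R_\theta)\geq\frac12\log2$, whereas $h(f,\mathrm{id})=0$. The remaining problem is whether entropy is lower semicontinuous and, more precisely, how much of it is carried by horseshoes.

The known answer is qualitative. Positive entropy forces a resilient orbit, and therefore a horseshoe with two branches. This was proved in class $C^2$ in \cite{GLW} and in class $C^1$ by Hurder \cite{Hurder}; see also \cite{Walczak}. Jorquera \cite{Jorquera} proved that the entropy of a $C^2$ action equals that of its restriction to the nonwandering set. These results do not bound $\hs(S)$ from below in terms of $h(S)$, and to our knowledge the problem of lower semicontinuity has remained open. Our first theorem gives a universal bound for smooth actions.

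\begin{theorem}[Persistence of half the entropy]\label{thm:half}
If $S$ consists of $C^\infty$ diffeomorphisms, then
\[
 h(S)\leq2\,\hs(S).
\]
In particular, for all tuples of homeomorphisms $S_j$ converging uniformly to $S$,
\[
 \liminf_{j\to\infty}h(S_j)\geq\tfrac12\,h(S).
\]
\end{theorem}

Our second theorem shows that lower semicontinuity fails, and that neither the constant nor the regularity in Theorem~\ref{thm:half} can be improved.

\begin{theorem}[Loss of entropy]\label{thm:loss}
Let $\varepsilon>0$ and let $r\geq1$ be an integer. For each of the following properties there are tuples $S$ and $S_j$, with $h(S)>0$, that satisfy it.
\begin{enumerate}
\item[(a)] All the maps are $C^\infty$ diffeomorphisms, $S_j\to S$ in the $C^\infty$ topology, and $h(S_j)\leq(\frac12+\varepsilon)h(S)$ for every $j$.
\item[(b)] All the maps are $C^r$ diffeomorphisms, $S_j\to S$ in the $C^r$ topology, and $h(S_j)\leq(\frac13+\varepsilon)h(S)$ for every $j$.
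\item[(c)] All the maps are homeomorphisms, $S_j\to S$ uniformly, and $h(S_j)=0$ for every $j$.
\end{enumerate}
\end{theorem}

By \eqref{eq:basic}, the infimum of $\hs(S)/h(S)$ over smooth tuples of positive entropy is therefore exactly $1/2$. Thus the theorems of Misiurewicz--Szlenk and Katok extend to smooth circle actions with the loss of a factor two, and this loss cannot be avoided. It comes from words that travel far from a given arc. Closing such a word into a horseshoe may double its length without producing new branches. For minimal actions the return takes bounded time, and nothing is lost.

\begin{proposition}[Minimal actions]\label{prop:minimal}
If every orbit of $\Gamma$ is dense, then $h(S)=\hs(S)$. In particular, $h$ is lower semicontinuous at $S$ in the $C^0$ topology.
\end{proposition}

Section~\ref{sec:arcs} expresses entropy through disjoint images of arcs and proves Proposition~\ref{prop:minimal}. Section~\ref{sec:gaps} studies the gaps, which are the components of the orbit of an arc. The control of distortion along distinct gaps is the classical argument of Schwartz \cite{Schwartz} and Sacksteder \cite{Sacksteder}. It was applied to entropy in \cite{GLW,Jorquera}.

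Section~\ref{sec:half} proves Theorem~\ref{thm:half}. The order of the circle lets us bring back all the images that lie in one gap, using only linearly many words. This is where the factor two appears. We must then show that the number of gaps and the number of images in each gap cannot both grow exponentially during the same stretch of time. Two words that travel through exponentially small gaps, and start and end in the same gaps, agree at many points. Interpolation then shows that they are superexponentially close. This step uses derivatives of all orders, through a rescaling in the spirit of Yomdin \cite{Yomdin}.

Section~\ref{sec:examples} proves Theorem~\ref{thm:loss}, using variants of the standard action of the wreath product $\mathbb Z\wr\mathbb Z$ on the line. Section~\ref{sec:bundles} transfers both theorems to foliated circle bundles, and Section~\ref{sec:questions} lists what remains open.

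\section{Disjoint arcs and horseshoes}\label{sec:arcs}

No differentiability is assumed in this section. For an arc $J$, let $N_n(J)$ be the largest number of pairwise disjoint arcs of the form $wJ$, where $w$ is a word of length at most $n$. Put
\[
 a(J)=\limsup_{n\to\infty}\frac1n\log N_n(J).
\]
If $J'\subset J$, then $a(J')\geq a(J)$.

\begin{lemma}\label{lem:arcs}
One has $h(S)=\sup_Ja(J)$.
\end{lemma}

\begin{proof}
Let $x$ be the midpoint of $J$. If the arcs $w_iJ$ are pairwise disjoint, then $w_i^{-1}w_j(x)\notin J$ for $i\neq j$. So the points $w_i(x)$ are $(n,|J|/2)$-separated, and $a(J)\leq h(S)$.

Conversely, let $\varepsilon<1/2$ and divide $\T$ into arcs $J_1,\dots,J_q$ of length at most $\varepsilon/2$. Consider two consecutive points of an $(n,\varepsilon)$-separated set. Some word $w$ of length at most $n$ maps the arc between them over some $J_i$, so this arc contains $w^{-1}J_i$. The arcs between consecutive points are disjoint. Hence $s_n(\varepsilon)\leq\sum_iN_n(J_i)$.
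\end{proof}

Composing the branches of a horseshoe gives $N_{kn}(J)\geq N^k$. Moreover, the conditions in Definition~\ref{def:horseshoe} are open in the $C^0$ topology. These two facts prove \eqref{eq:basic}.

The next lemma turns returns to a compact part of the open set $\Gamma J$ into horseshoes.

\begin{lemma}\label{lem:return}
Let $J$ be an arc and let $Z\subset\Gamma J$ be compact. There is $c>0$ with the following property. If $w_1,\dots,w_N$ have length at most $n$, and the arcs $w_iJ$ are pairwise disjoint and all meet $Z$, then
\[
 N\leq c\,e^{n\hs(S)}.
\]
\end{lemma}

\begin{proof}
Cover $Z$ by arcs $O_1,\dots,O_q$ for which there are words $u_l$, of length at most some $n_0\geq1$, with $u_l(\overline{O_l})\subset J$. Choose $\tau>0$ so that every arc of length less than $\tau$ that meets $Z$ lies in some $O_l$. At most $1/\tau$ of the arcs $w_iJ$ have length at least $\tau$.

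Among the arcs $w_iJ$ contained in $O_l$, retain every second one in their linear order. The retained arcs have disjoint closures, so the corresponding words $u_lw_i$ form a horseshoe of length $n+n_0$. Therefore
\[
 N\leq\tau^{-1}+2q\,e^{(n+n_0)\hs(S)}.\qedhere
\]
\end{proof}

Taking $Z=\T$ gives
\begin{equation}\label{eq:full}
 \Gamma J=\T\quad\Longrightarrow\quad a(J)\leq\hs(S).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:minimal}]
For a minimal action, $\Gamma J=\T$ for every arc $J$. Apply \eqref{eq:full}, Lemma~\ref{lem:arcs} and \eqref{eq:basic}.
\end{proof}

\section{Gaps and distortion}\label{sec:gaps}

In this section and the next, $S$ consists of $C^\infty$ diffeomorphisms. We lift maps and intervals to $\mathbb R$ when convenient. Fix $L\geq2$ and $\kappa\geq1$ such that, for every letter $s$, one has $L^{-1}\leq Ds\leq L$ and the function $\log Ds$ is $\kappa$-Lipschitz. For a word $w=s_l\cdots s_1$ we write $w_k=s_k\cdots s_1$, with $w_0=\mathrm{id}$.

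\subsection{Distortion estimates}

The \emph{distortion} of $w$ on an interval $I$ is $\sup_IDw/\inf_IDw$. By the chain rule,
\begin{equation}\label{eq:distortion}
 \log\frac{\sup_IDw}{\inf_IDw}\leq\kappa\sum_{k<l}|w_kI|.
\end{equation}
We also use Schwartz's estimate in the following form. Put $c_0=(\log2)/(2\kappa)$.

\begin{lemma}\label{lem:schwartz}
If $\rho\sum_{k<l}Dw_k(x)\leq c_0$, then
\[
 \tfrac12Dw_k(x)\leq Dw_k(y)\leq2Dw_k(x)
 \qquad(|y-x|\leq\rho,\ 0\leq k\leq l).
\]
\end{lemma}

\begin{proof}
Suppose that the assertion holds for all $j<k$. Then $w_j$ maps the interval between $x$ and $y$ to an interval of length at most $2\rho Dw_j(x)$. By \eqref{eq:distortion}, the distortion of $w_k$ on this interval is at most $e^{2\kappa c_0}=2$.
\end{proof}

\subsection{The gaps of an arc}\label{subsec:gaps}

Let $J$ be an arc with $\Gamma J\neq\T$, and let $V$ be the component of $\Gamma J$ that contains $J$. The components of $\Gamma J$ form the family
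\[
 \cA=\{\gamma V:\gamma\in\Gamma\},
\]
and we call them \emph{gaps}. Distinct gaps are disjoint, so at most $1/t$ gaps have length at least $t$.

For $A,B\in\cA$, let $d(A,B)$ be the least length of a word that maps $A$ onto $B$. A word of this length that does so is a \emph{geodesic} from $A$ to $B$. If $w$ is such a geodesic, the gaps $w_kA$ are distinct. Hence \eqref{eq:distortion} gives
\begin{equation}\label{eq:geodesic}
 \text{every geodesic starting at $A$ has distortion at most $e^\kappa$ on $A$.}
\end{equation}

Let $K$ be the boundary of $\Gamma J$. It is closed, invariant and nowhere dense, and every gap is a component of $\T\setminus K$. We will need to know that each gap has many neighbors of comparable size.

\begin{lemma}\label{lem:neighbors}
Suppose that $\cA$ is infinite. For every integer $r\geq1$ there is $R\geq1$ with the following property. For each gap $A=(x,x+|A|)$, the interval $[x,x+R|A|]$ contains $r$ distinct components of the complement of $K$, each of length at least $|A|/R$.
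\end{lemma}

\begin{proof}
Put $V_0=V$. Given $V_i$, let $V_{i+1}$ be the component of $\T\setminus K$ whose left endpoint is the right endpoint of $V_i$, if there is one. Stop at $V_j$, where either $j=r$ or $V_{j+1}$ does not exist. Since $K$ is infinite, the components $V_0,\dots,V_j$ are distinct, and the union $H$ of their closures is a proper closed interval. Let $y$ be its right endpoint.

Let $w$ be a geodesic starting at $V$. For each $i\leq j$ the components $w_kV_i$ are distinct as $k$ varies, because $w_kV$ is the $i$th left neighbor of $w_kV_i$. Thus $\sum_k|w_kH|\leq r+1$. By \eqref{eq:distortion}, every $w_k$ has distortion at most $e^{\kappa(r+1)}$ on $H$, and so
\[
 \sum_kDw_k(y)\leq(r+1)e^{\kappa(r+1)}/|H|.
\]
Lemma~\ref{lem:schwartz} gives $\rho\in(0,1-|H|)$, independent of $w$, such that $w$ has distortion at most $4e^{\kappa(r+1)}$ on $H'=H\cup[y,y+\rho]$.

The interval $H'$ contains $r$ components of $\T\setminus K$. This is clear if $j=r$. Otherwise $K$ accumulates at $y$ from the right, and $(y,y+\rho)$ contains infinitely many components, since $K$ is nowhere dense. Fix $r$ components in $H'$. Their images under a geodesic from $V$ to $A$ have the required properties, with $R$ independent of $A$.
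\end{proof}

\section{Persistence of half the entropy}\label{sec:half}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Write $p=\hs(S)$ and fix $\chi>0$. We will prove that
\begin{equation}\label{eq:goal}
 a(J)\leq\max\{2p,2\chi\}\qquad\text{for every arc }J.
\end{equation}
The theorem then follows from Lemma~\ref{lem:arcs} and \eqref{eq:basic}, on letting $\chi\to0$.

Choose $\delta\in(0,1/3)$ such that
\begin{equation}\label{eq:delta}
 3\delta e^\kappa\leq c_0(1-e^{-\chi}).
\end{equation}
Choose also a finite family $\cU$ of arcs of length $3\delta$ such that every closed interval of length at most $\delta$ lies in one of them. These choices do not depend on $J$.

Now let $J$ be an arc with $\Gamma J\neq\T$. We use the notation of Section~\ref{subsec:gaps}, and we denote by $\cU_J$ the set of members of $\cU$ that contain the closure of some gap. We first count the images of $J$ that lie in a single gap.

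\begin{claim}\label{claim:one-gap}
There is $C>0$ such that, for every $n$ and every gap $W$, at most $C(n+1)e^{2pn}$ pairwise disjoint subarcs of $W$ are images of $J$ under words of length at most $n$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:one-gap}]
For a point $z$ of a gap $A=(x,x+|A|)$, let $\pi(z)=(z-x)/|A|$ be its relative position. Fix $z_0\in J$, and choose $b>0$ such that
\[
 b\leq\pi(z_0)\leq1-b,\qquad L^2b\leq\tfrac12.
\]
Call a point $z$ \emph{left} if $\pi(z)<b$, \emph{right} if $\pi(z)>1-b$, and \emph{central} otherwise. A letter multiplies $\pi$ by at most $L^2$, so it cannot send a left point to a right point. In the same way, it cannot send a right point to a left point. By \eqref{eq:geodesic}, a geodesic from any gap to $V$ sends the central points of that gap into the compact set
\[
 Z=\{z\in V:e^{-\kappa}b\leq\pi(z)\leq1-e^{-\kappa}b\}\subset\Gamma J.
\]

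Consider a family of words of length at most $n$ that map $J$ to pairwise disjoint subarcs of $W$. Let $E$ be the set of images of $z_0$ under these words. We will find $2n+1$ words of length at most $n$ such that each point of $E$ is sent into $Z$ by one of them.

A geodesic from $W$ to $V$ works for all the central points of $E$. To treat the left points, let $w$ be the word of the family for which $w(z_0)$ is the leftmost point of $E$, and let $l$ be its length. For a left point $z\in E$, put
\[
 z^{(k)}=w_kw^{-1}(z)\in w_kV,\qquad0\leq k\leq l.
\]
Since $w$ preserves the order, $z^{(0)}\geq z_0$ in $V$. So $z^{(0)}$ is not left, while $z^{(l)}=z$ is left. Hence $z^{(k)}$ is central for some $k<l$. Let $v^{(k)}$ be the word $w_kw^{-1}$, of length $l-k$, followed by a geodesic from $w_kV$ to $V$. This geodesic has length at most $k$. Therefore $v^{(k)}$ has length at most $n$ and sends $z$ into $Z$. There are at most $n$ such words, and they do not depend on $z$. The right points are treated in the same way, using the rightmost point of $E$.

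For each of the $2n+1$ words $v$, compose $v$ with those words of the family whose point of $E$ it sends into $Z$. The resulting words have length at most $2n$, and their images of $J$ are pairwise disjoint and meet $Z$. Lemma~\ref{lem:return} gives $\#E\leq(2n+1)ce^{2pn}$.
\end{proof}

We next count the gaps. Their growth is controlled by arcs whose orbit is larger than that of $J$.

\begin{claim}\label{claim:gap-count}
Let $\alpha>2\chi$, and suppose that $\alpha>a(U)$ for every $U\in\cU_J$. There is $C>0$ such that, for every gap $A$ and every $n\geq0$,
\[
 \#\{B\in\cA:d(A,B)\leq n\}\leq C|A|^{-2}e^{\alpha n}.
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:gap-count}]
At most $1/\delta$ gaps have length at least $\delta$, so we need only count those with $|B|<\delta$. Choose a geodesic $w$ from $A$ to $B$, of length $l\leq n$, and write $A_k=w_kA$. Let $k_0$ be the least index such that $|A_k|<\delta$ for all $k\geq k_0$. Either $k_0=0$ or $|A_{k_0-1}|\geq\delta$. In both cases
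\[
 |A_{k_0}|\geq t:=\delta|A|/L.
\]
Choose $k\in[k_0,l]$ that maximizes $e^{\chi k}|A_k|$, and put $A'=A_k$. Then
\begin{equation}\label{eq:hyperbolic-time}
 te^{-\chi k}\leq|A'|<\delta,\qquad
 |A_{k+j}|\leq e^{-\chi j}|A'|\quad(0\leq j\leq l-k).
\end{equation}
Fix $U\in\cU_J$ that contains $\overline{A'}$ and depends only on $A'$. Let $v=ww_k^{-1}$ be the final part of $w$, which is a geodesic from $A'$ to $B$. For $x\in A'$, \eqref{eq:geodesic} and \eqref{eq:hyperbolic-time} give $Dv_j(x)\leq e^\kappa e^{-\chi j}$. By \eqref{eq:delta}, Lemma~\ref{lem:schwartz} applies with $\rho=3\delta$. It gives
\begin{equation}\label{eq:comparable}
 B\subset vU,\qquad|vU|\leq T|B|,\qquad\text{where }T=2e^\kappa/|A'|.
\end{equation}

Fix $k$ and $A'$, and consider the gaps $B$ that lead to these choices. They satisfy $L^{-n}\leq|B|/|A'|\leq1$. We may therefore divide them into $n+1$ classes, in each of which $\beta/L<|B|\leq\beta$ for some $\beta$. The gaps $B$ are disjoint, so by \eqref{eq:comparable} each arc $vU$ in a class meets at most $3LT$ arcs of that class, itself included. Thus a fraction at least $1/(3LT)$ of the arcs $vU$ in a class can be chosen pairwise disjoint. The number of gaps $B$ that lead to $k$ and $A'$ is consequently at most
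\[
 3LT(n+1)N_{n-k}(U).
\]
By \eqref{eq:hyperbolic-time}, there are at most $e^{\chi k}/t$ choices of $A'$, and $T\leq2e^\kappa e^{\chi k}/t$. The number of gaps with $|B|<\delta$ and $d(A,B)\leq n$ is therefore at most
\[
 6Le^\kappa t^{-2}(n+1)\sum_{k=0}^ne^{2\chi k}\sum_{U\in\cU_J}N_{n-k}(U).
\]
The claim follows from the assumptions on $\alpha$.
\end{proof}

Multiplying the two estimates would add their exponents. The next claim avoids this. It says that a passage through very small gaps is determined, to very high precision, by its first and last gaps.

\begin{claim}\label{claim:flat}
Suppose that $\cA$ is infinite, and let $\eta,Q>0$. The following holds for all sufficiently large $n$. Let $u$ and $v$ be words of length at most $n$ that map a gap $A$ onto the same gap $B$. If all the gaps $u_kA$ and $v_kA$, $k\geq0$, have length less than $e^{-\eta n}$, then
\[
 \sup_{z\in A}|u(z)-v(z)|\leq e^{-Qn}.
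\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:flat}]
Choose an integer $r\geq2$ with $\eta r>Q$, and let $R$ be given by Lemma~\ref{lem:neighbors}. Put $\lambda=ne^{-\eta n}$, which tends to zero. The constants $C_i$ below do not depend on $n$, $A$, $u$ or $v$.

Write $u=s_l\cdots s_1$ and $u_kA=(x_k,x_k+t_k)$, with lifts chosen so that $s_k(x_{k-1})=x_k$. Rescale each of these gaps to $(0,\lambda)$. The letter $s_k$ becomes
\[
 \sigma_k(y)=\frac{\lambda}{t_k}
 \Bigl(s_k\bigl(x_{k-1}+t_{k-1}y/\lambda\bigr)-x_k\Bigr).
\]
This map fixes $0$ and $\lambda$, so its derivative equals one somewhere between them. Since $t_{k-1}/\lambda\leq1/n$, we also have
\[
 |D^j\sigma_k|\leq L\,\|D^js_k\|_\infty\,n^{1-j}\qquad(2\leq j\leq r).
\]
Hence $\sigma_k$ is within $C_1/n$ of the identity in $C^r([-1,1])$.

It follows that the compositions $F_k=\sigma_k\circ\dots\circ\sigma_1$ map $[0,e^{-C_1}]$ into $[0,1]$, and that $DF_k\leq e^{C_1}$ on that interval. Let $m_j(k)$ be the supremum of $|D^jF_k|$ there. For $2\leq j\leq r$ the chain rule gives
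\[
 m_j(k+1)\leq\Bigl(1+\frac{C_1}n\Bigr)m_j(k)
 +\frac{C_1}nP_j\bigl(m_1(k),\dots,m_{j-1}(k)\bigr),
\]
where $P_j$ is a universal polynomial. Since $l\leq n$, induction on $j$ shows that $F=F_l$ has $C^r$ norm at most $C_2$ on $[0,e^{-C_1}]$. The map $F$ is $u$, written in the rescaled coordinates of $A$ and $B$. The same bound holds for the map $G$ that represents $v$ in these coordinates.

For large $n$ we have $R\lambda\leq e^{-C_1}$. Both $F$ and $G$ fix $0$ and $\lambda$ and have bounded second derivative. Therefore
\[
 |F(y)-y|\leq C_3\lambda^2,\qquad|G(y)-y|\leq C_3\lambda^2
 \qquad(0\leq y\leq R\lambda).
\]
By Lemma~\ref{lem:neighbors}, the interval $[0,R\lambda]$ contains $r$ rescaled components of the complement of $K$, each of length at least $\lambda/R$. Let $O$ be one of them. For large $n$, both $F(O)$ and $G(O)$ contain the midpoint of $O$. Since $K$ is invariant, both are components of its complement in the rescaled coordinate of $B$. Hence $F(O)=G(O)$, and $F$ and $G$ agree at the left endpoint of $O$.

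Thus $F-G$ has $r$ distinct zeros in $[0,R\lambda]$, and its $r$th derivative is bounded by $2C_2$. Rolle's theorem gives $|F-G|\leq2C_2(R\lambda)^r$ on this interval. Since $|B|\leq\lambda$, we obtain
\[
 \sup_A|u-v|\leq2C_2(Rn)^re^{-\eta rn},
\]
which is at most $e^{-Qn}$ for large $n$.
\end{proof}

We now combine the three estimates.

\begin{claim}\label{claim:step}
Either $a(J)\leq\max\{2p,2\chi\}$, or $a(J)\leq a(U)$ for some $U\in\cU_J$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:step}]
If $\cA$ is finite, Claim~\ref{claim:one-gap} gives $a(J)\leq2p$. Suppose that $\cA$ is infinite. Let $\alpha$ be larger than $2p$, than $2\chi$, and than $a(U)$ for every $U\in\cU_J$. Since $\cU_J$ is finite, it suffices to show that $a(J)\leq\alpha$. Fix $\eta>0$, put $Q=1+\log L$, and let $n$ be large. The constants denoted by $C$ do not depend on $n$.

Take $N_n(J)$ words of length at most $n$ whose images of $J$ are pairwise disjoint. For each such word $w$, let $k$ be the last index with $|w_kV|\geq e^{-\eta n}$. Put $l=k$ if $k$ is the length of $w$, and $l=k+1$ otherwise. Write
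\[
 w=uw_l,\qquad A=w_lV,\qquad B=wV.
\]
Then $|A|\geq e^{-\eta n}/L$ and $d(A,B)\leq n-l$. If $|A|\geq e^{-\eta n}$, the word $u$ is empty. Otherwise all the gaps $u_jA$ have length less than $e^{-\eta n}$.

Group the words according to the triple $(l,A,B)$. For a given $l$ there are at most $Le^{\eta n}$ choices of $A$. By Claim~\ref{claim:gap-count}, the number of groups with this value of $l$ is at most
\begin{equation}\label{eq:groups}
 Ce^{3\eta n}e^{\alpha(n-l)}.
\end{equation}

Fix one group, and let $u_*$ be the final part $u$ of one of its words. By Claim~\ref{claim:flat}, the final parts of all its words are within $e^{-Qn}$ of $u_*$ on $A$. This is trivially true when $|A|\geq e^{-\eta n}$. So the endpoints of $u_*w_lJ$ are within $e^{-Qn}$ of those of $wJ$.

The arcs $wJ$ in the group are disjoint subarcs of $B$, each of length at least $L^{-n}|J|>2e^{-Qn}$. Retain every second one in their linear order. For the retained words the arcs $u_*w_lJ$ are pairwise disjoint, and hence so are the arcs $w_lJ\subset A$. By Claim~\ref{claim:one-gap}, the group has at most $Ce^{\alpha l}$ members. Together with \eqref{eq:groups}, this gives
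\[
 N_n(J)\leq C(n+1)e^{3\eta n}e^{\alpha n}.
\]
Since $\eta$ is arbitrary, $a(J)\leq\alpha$.
\end{proof}

We can now prove \eqref{eq:goal}. An arc $U\in\cU_J$ contains a gap, and therefore an image of $J$. It also contains the endpoints of that gap, which are not in $\Gamma J$. Thus
\[
 \Gamma J\subsetneq\Gamma U\qquad(U\in\cU_J).
\]
Suppose that $a(J)>\max\{2p,2\chi\}$ for some arc $J$. By \eqref{eq:full} we have $\Gamma J\neq\T$. Claim~\ref{claim:step} then gives $U_1\in\cU$ with $a(U_1)\geq a(J)$ and $\Gamma J\subsetneq\Gamma U_1$. The same argument applies to $U_1$, with the same family $\cU$. Repeating it produces an infinite chain
\[
 \Gamma U_1\subsetneq\Gamma U_2\subsetneq\cdots,\qquad U_i\in\cU.
\]
This is impossible, because $\cU$ is finite.
\end{proof}

\section{Loss of entropy}\label{sec:examples}

\begin{proof}[Proof of Theorem~\ref{thm:loss}]
Parts (a) and (b) come from one construction. Identify $\T$ smoothly with the real projective line. Let $\Lambda$ be a free group of M\"obius transformations with basis $f_1,\dots,f_m$. Let $I$ be a closed interval whose translates $\gamma I$, $\gamma\in\Lambda$, have pairwise disjoint interiors. We make the following choices.
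\begin{itemize}
\item For (a), take $m=1$, $f_1(x)=x+1$ on $\mathbb R\cup\{\infty\}$, and $I=[0,1]$.
\item For (b), take a Fuchsian Schottky group of rank $m$, and let $I$ lie in a fundamental domain for its action on the complement of the limit set.
\end{itemize}
We call the word length $|\gamma|$ in this basis the \emph{depth} of $\gamma$.

Identify $I$ smoothly with $[0,1]$. Let $\varphi^t$ be the flow of a smooth vector field that is supported in the interior of $I$ and equals $\partial_x$ on $[1/4,3/4]$. Fix integers $M\geq\max\{2,m^2\}$ and $q\geq1$, and a number $0<\sigma\leq1/M$. Put
\[
 \theta_0=0,\qquad\theta_k=\sigma^k/8\quad(k\geq1).
\]
Define $g$ by
\[
 g=\gamma\circ\varphi^{\theta_{|\gamma|}}\circ\gamma^{-1}
 \quad\text{on }\gamma I,\qquad\gamma\in\Lambda,
\]
and by the identity elsewhere. Let $g_D$ equal $g$ on the intervals $\gamma I$ with $|\gamma|\leq D$, and the identity elsewhere. Finally, let $u$ be a smooth diffeomorphism supported in the interior of $I$ such that
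\[
 u(x)=\tfrac12+\sigma^q\bigl(x-\tfrac12\bigr)
 \qquad\text{on }J=\bigl(\tfrac38,\tfrac58\bigr).
\]
The tuple $S$ consists of $u$ and the maps $f_ig^j$, for $1\leq i\leq m$ and $0\leq j<M$. The tuple $S_D$ is obtained by replacing $g$ with $g_D$.

\begin{claim}\label{claim:regularity}
In case \textup{(a)}, $S$ consists of $C^\infty$ diffeomorphisms and $S_D\to S$ in the $C^\infty$ topology. In case \textup{(b)}, the same holds in class $C^r$ if $\sigma$ is small enough.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:regularity}]
For $|t|\leq1$, the $C^r$ distance from $\gamma\varphi^t\gamma^{-1}$ to the identity is at most $|t|$ times a fixed polynomial in the $C^{r+1}$ norms of $\gamma$ and $\gamma^{-1}$. These norms grow polynomially in $|\gamma|$ in case (a), and at most exponentially in case (b). The pieces of $g$ have disjoint supports, and $\theta_k=\sigma^k/8$. Hence $(g_D)$ is a Cauchy sequence in $C^r$: for every $r$ in case (a), and for the given $r$ and small $\sigma$ in case (b). Its limit $g$ has positive derivative, so it is a diffeomorphism.
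\end{proof}

A word that moves away from $I$ can record one of $M$ digits at each step.

\begin{claim}\label{claim:lower}
One has $h(S)\geq\frac q{q+1}\log(mM)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:lower}]
Given $k\geq1$, put $l=\lceil k/q\rceil+1$. Then $u^lJ\subset J$ has length at most $\theta_k$ in the coordinate of $I$. The word
\[
 (f_{i_k}g^{j_k})\cdots(f_{i_1}g^{j_1})\,f_1\,u^l
\]
has length $k+l+1$. It maps $J$ onto $\gamma\varphi^tu^lJ$, where
\[
 \gamma=f_{i_k}\cdots f_{i_1}f_1,\qquad
 t=\sum_{e=1}^kj_e\theta_e\in[0,1/8].
\]
For these values of $t$, the map $\varphi^t$ is a translation on $J$. Since $(M-1)\theta_{e+1}\leq\theta_e-\theta_{e+1}$ for $e\geq1$, different strings $(j_1,\dots,j_k)$ give values of $t$ at least $\theta_k$ apart. Different strings $(i_1,\dots,i_k)$ give different elements $\gamma$. The $(mM)^k$ images of $J$ are therefore pairwise disjoint, and Lemma~\ref{lem:arcs} applies.
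\end{proof}

A word that comes back to $I$ passes through the same depths again, and the digits recorded at one depth simply add. After truncation, only such returning parts of a word can record many digits.

\begin{claim}\label{claim:upper}
For every $D$ one has $h(S_D)\leq\log(16\sqrt M)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:upper}]
We bound $a(J')$ for the tuple $S_D$ and an arbitrary arc $J'$. If $J'$ misses the interiors of all the intervals $\gamma I$, a word of length $n$ acts on it as an element of $\Lambda$ of depth at most $n$. Then $a(J')\leq\log(2m+1)\leq\log(4\sqrt M)$. Otherwise we may shrink $J'$ and assume that $J'\subset\gamma_0I$ for some $\gamma_0\in\Lambda$. It then suffices to count the restrictions to $\gamma_0I$ of the words of length $n$.

Such a word determines a walk $\gamma_0,\gamma_1,\dots,\gamma_n$ in $\Lambda$, which stays in place at the letters $u^{\pm1}$ and moves at all the others. Its restriction to $\gamma_0I$ is $\gamma_n\psi\gamma_0^{-1}$. Here $\psi$ is a composition of flow maps, one for each move, and of the letters $u^{\pm1}$ that occur at depth zero.

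Define the \emph{type} of the word by recording, for each letter, whether it is $u$, is $u^{-1}$, increases the depth, or decreases the depth. There are at most $4^n$ types, and the type determines the sequence of depths. Fix a type.

Consider an excursion between two consecutive visits to depth zero, and suppose that it contains $\ell$ moves. Its contribution to $\psi$ is $\varphi^t$, where
\[
 t=\sum_{1\leq k\leq D}n_k\theta_k,\qquad
 n_k\in\mathbb Z,\quad|n_k|\leq(M-1)c_k.
\]
Here $c_k$ is the number of moves of the excursion that start or end at depth $k$. We have $\sum_kc_k\leq2\ell$, and at most $\ell/2$ positive depths are visited. For a visited depth $k$, the integer $n_k$ has at most $2Mc_k\leq M2^{c_k}$ possible values. The excursion therefore contributes one of at most $(4\sqrt M)^\ell$ maps.

Let $b$ be the time of the last visit to depth zero, and put $b=0$ if there is no such visit. All the excursions together have at most $(4\sqrt M)^b$ possible contributions. The parts before the first visit and after time $b$ each contribute a single flow map. Since only the depths $1,\dots,D$ are active, each of these maps has at most $(2Mn+1)^D$ possible values. Finally, $\gamma_n$ has at most $(2m+1)^{n-b}\leq(4\sqrt M)^{n-b}$ possible values.

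Summing over the types, the number of restrictions is at most $(2Mn+1)^{2D}(16\sqrt M)^n$. The claim follows from Lemma~\ref{lem:arcs}.
\end{proof}

Claims~\ref{claim:lower} and~\ref{claim:upper} give
\[
 \frac{h(S_D)}{h(S)}\leq\frac{q+1}q\cdot\frac{\log(16\sqrt M)}{\log(mM)}.
\]
For $m=1$, the right-hand side tends to $1/2$ as $M,q\to\infty$. For $M=m^2$, it tends to $1/3$ as $m,q\to\infty$. The bound does not depend on $\sigma$, so Claim~\ref{claim:regularity} completes the proof of (a) and (b).

For (c), take $f=f_1$ and $I$ as in case (a). Choose commuting homeomorphisms $\psi_1,\psi_2,\dots$ of $I$ that freely generate an abelian group, and an arc $J\subset I$ whose images under this group are pairwise disjoint. They are obtained by Denjoy's construction: start with rationally independent translations of $\mathbb R$, blow up one orbit, and identify the resulting line with the interior of $I$.

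Let $g=f^k\psi_kf^{-k}$ on $f^kI$ for $k\geq1$, and let $g$ be the identity elsewhere. Define $g_D$ by keeping only the pieces with $k\leq D$. Since $|f^kI|\to0$, the tuples $S_D=(f,fg_D)$ converge uniformly to $S=(f,fg)$. The $2^k$ words $(fg^{j_k})\cdots(fg^{j_1})f$, with $j_e\in\{0,1\}$, map $J$ to pairwise disjoint arcs. Hence $h(S)\geq\log2$.

On the other hand, the restriction to $f^iI$ of a word of length at most $n$ in $S_D$ has the form
\[
 f^{i+e}\,\psi_1^{n_1}\cdots\psi_D^{n_D}\,f^{-i},
 \qquad|e|,|n_1|,\dots,|n_D|\leq n.
\]
There are polynomially many such maps, and every arc has a subarc in some $f^iI$. Therefore $h(S_D)=0$.
\end{proof}

\section{Foliated circle bundles}\label{sec:bundles}

Let $X$ be a closed connected Riemannian manifold with a base point. For $\gamma\in\pi_1(X)$, let $\|\gamma\|$ be the least length of a based loop that represents it. Given an orientation-preserving action $\rho$ of $\pi_1(X)$ on $\T$, define $H(\rho)$ in the same way as $h(S)$, using the maps $\rho(\gamma)$ with $\|\gamma\|\leq n$ in place of the words of length at most $n$. Up to normalization, this is the geometric entropy \cite{GLW} of the suspension foliation, when its leaves carry the metric lifted from $X$.

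\begin{corollary}\label{cor:bundles}
If $\rho$ is an action by $C^\infty$ diffeomorphisms and $\rho_j\to\rho$ in the $C^0$ topology, then
\[
 \liminf_{j\to\infty}H(\rho_j)\geq\tfrac12H(\rho).
\]
The constant $1/2$ is optimal, even when $X$ is a surface and the convergence is $C^\infty$.
\end{corollary}

\begin{proof}
Let $d_0$ be the diameter of $X$. For $\Delta>2d_0$, let $S_\Delta(\rho)$ be the tuple of the maps $\rho(\gamma)$ with $\|\gamma\|\leq\Delta$. A based loop of length $\ell$ is homotopic to a product of at most $\ell/(\Delta-2d_0)+1$ based loops of length at most $\Delta$. Consequently, for every action $\rho'$,
\[
 \frac{h(S_\Delta(\rho'))}{\Delta}\leq H(\rho')\leq
 \frac{h(S_\Delta(\rho'))}{\Delta-2d_0}.
\]
Theorem~\ref{thm:half} gives $\liminf_jH(\rho_j)\geq\frac12(1-2d_0/\Delta)H(\rho)$. Now let $\Delta\to\infty$.

For optimality, take the tuples of Theorem~\ref{thm:loss}(a), and a bouquet of circles of length one with one circle for each generator. Embed the bouquet in $\mathbb R^3$ preserving lengths, and let $X$ be the smooth boundary of a thin regular neighborhood. Given $\tau>0$, the neighborhood can be chosen so that $X$ has a based $(1+\tau)$-Lipschitz map to the bouquet, and so that each circle is the image of a based loop of length at most $1+\tau$. Each of our tuples $S'$ then defines an action $\rho'$ of $\pi_1(X)$ with
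\[
 (1+\tau)^{-1}h(S')\leq H(\rho')\leq(1+\tau)h(S').
\]
Thus $H(\rho_j)\leq(1+\tau)^2(\frac12+\varepsilon)H(\rho)$, where $\tau$ and $\varepsilon$ are arbitrarily small.
\end{proof}

\section{Questions}\label{sec:questions}

Our proof of Theorem~\ref{thm:half} uses that every generator is defined on the whole of every gap. It therefore does not cover general holonomy pseudogroups.

\begin{question}
Does the bound of one half hold for every $C^\infty$ codimension-one foliation of a closed manifold?
\end{question}

\begin{question}[Finite regularity]
For finite $r\geq1$, is the infimum of $\hs(S)/h(S)$ over $C^r$ tuples of positive entropy strictly positive? By Theorem~\ref{thm:loss}, it is at most $1/3$.
\end{question}

\begin{question}[Analytic actions]
The smooth examples of Section~\ref{sec:examples} use a diffeomorphism that is infinitely tangent to the identity at a point. Does $h(S)=\hs(S)$ hold for every tuple of real-analytic diffeomorphisms?
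\end{question}

\begin{thebibliography}{99}

\bibitem{GLW}
\'E. Ghys, R. Langevin, and P. Walczak, \emph{Entropie g\'eom\'etrique des feuilletages}, Acta Math. \textbf{160} (1988), 105--142.

\bibitem{Hurder}
S. Hurder, \emph{Entropy and dynamics of $C^1$ foliations}, preprint, 2000.

\bibitem{Jorquera}
E. Jorquera, \emph{On the topological entropy for group actions on the circle}, Fund. Math. \textbf{204} (2009), 177--187.

\bibitem{Katok}
A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{51} (1980), 137--173.

\bibitem{Mis}
M. Misiurewicz, \emph{Horseshoes for mappings of the interval}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. \textbf{27} (1979), 167--169.

\bibitem{MS}
M. Misiurewicz and W. Szlenk, \emph{Entropy of piecewise monotone mappings}, Studia Math. \textbf{67} (1980), 45--63.

\bibitem{Sacksteder}
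R. Sacksteder, \emph{Foliations and pseudogroups}, Amer. J. Math. \textbf{87} (1965), 79--102.

\bibitem{Schwartz}
A. J. Schwartz, \emph{A generalization of a Poincar\'e--Bendixson theorem to closed two-dimensional manifolds}, Amer. J. Math. \textbf{85} (1963), 453--458.

\bibitem{Walczak}
P. Walczak, \emph{Dynamics of foliations, groups and pseudogroups}, Monografie Matematyczne, vol.~64, Birkh\"auser, Basel, 2004.

\bibitem{Yomdin}
Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. \textbf{57} (1987), 285--300.

\end{thebibliography}

\end{document}
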